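# Semirandom Graph Matching via Restricted Isometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that recovers the hidden vertex correspondence between two $\rho$-correlated $G(n,1/2)$ graphs after an adaptive adversary has flipped up to $\varepsilon_1 n$ pairs at every vertex of the first graph and up to $\varepsilon_2 n$ pairs at every vertex of the second. The algorithm succeeds for all constants with $\varepsilon_1+\varepsilon_2<\rho/4$. Above this threshold, exact recovery is impossible. The best previous polynomial-time guarantee known to us [Li25] confines the corruptions to a principal submatrix on $o(n/\log^{20}n)$ vertices.

The same method gives a polynomial-time additive approximation scheme for the edit distance between a random graph and an *arbitrary* graph, which may depend on it. The general scheme of [AFK02] takes quasi-polynomial time.

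We build on an idea that Błasiok, Buhai, Kothari and Steurer [BBKS24] introduced for semirandom planted clique. A restricted isometry property (RIP) of a tensored random operator limits the number of candidates that an adversary can make attractive, and a greedy algorithm can use this limit without certifying it. We prove such a property for the map $X\otimes Y\mapsto X^\top AY$ on sparse matrices $X,Y$.

## 1 Introduction

Graph matching asks for a bijection between the vertices of two graphs that aligns their edges as well as possible. In the standard average-case model [PG11], the inputs are two Erdős–Rényi graphs with edge correlation $\rho$, one of which has been relabeled. The case $\rho=1$ is random graph isomorphism [BES80]. For $\rho<1$, the first algorithms either took quasi-polynomial time [BCL+19] or needed $\rho\to1$ [DMWX21, FMWX23]. Polynomial time at constant correlation was achieved in [MRT23, MWXY23], and Ding and Li [DL22, DL23] reached every constant $\rho>0$ for Gaussian matrices and dense graphs.

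These polynomial-time algorithms compare delicate vertex statistics, and their analyses rely on the noise being independent. A degree, for example, moves by a standard deviation after only about $\sqrt n$ edge changes. We study a model in which a constant fraction of the input is adversarial. Here a graph is identified with its symmetric $\pm1$ adjacency matrix, with zeros on the diagonal.

**Definition 1.1** (Semirandom graph matching, $\mathsf{SRGM}(n,\rho,\varepsilon_1,\varepsilon_2)$).

1. *Draw correlated graphs.* Independently for each pair $\{i,k\}$, let $A^0_{ik},B^0_{ik}$ be uniform signs with $\mathbb E[A^0_{ik}B^0_{ik}]=\rho$.
2. *Corrupt both.* An adversary sees $A^0$ and $B^0$. It flips at most $\varepsilon_1n$ pairs at each vertex of $A^0$, giving $A$, and at most $\varepsilon_2n$ pairs at each vertex of $B^0$, giving $B'$.
3. *Relabel.* The adversary picks a permutation $\pi^*$ and sets $B_{\pi^*(i)\pi^*(k)}=B'_{ik}$.

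The task is to find $\pi^*$ given $A$ and $B$.

Ameen and Hajek [AH24] studied the statistical limits of matching with corrupted vertices. Li [Li25] gave a robust polynomial-time algorithm for Gaussian matrices with constant correlation. It allows the adversary to overwrite an $\varepsilon n\times\varepsilon n$ principal submatrix of each input, where $\varepsilon=o(\log^{-20}n)$. This left open whether any polynomial-time algorithm survives a constant rate of corruption. To our knowledge, the question was open in Definition 1.1 even for $\rho=1$, $\varepsilon_1=0$ and an arbitrarily small constant $\varepsilon_2>0$. The available method there is to guess the partners of $\Theta(\log n)$ vertices, which takes time $n^{\Theta(\log n)}$.

**This work.** We answer the question by showing that polynomial time suffices up to the statistical threshold.

**Theorem 1.2** (Main result). *Fix $\rho\in(0,1]$ and $\varepsilon_1,\varepsilon_2\ge0$.*

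1. *If $\varepsilon_1+\varepsilon_2\le\rho/4-\gamma$ for a constant $\gamma>0$, then a randomized algorithm running in time $n^{O(\gamma^{-2}\log(1/\gamma))}$ recovers $\pi^*$ in $\mathsf{SRGM}(n,\rho,\varepsilon_1,\varepsilon_2)$ with probability $1-o(1)$.*
2. *If $\varepsilon_1+\varepsilon_2>\rho/4$, then there is an adversary against which no algorithm, efficient or not, recovers $\pi^*$ with probability above $1/2+o(1)$.*

The theorem covers the model of [Li25]. The signs of two standard Gaussians with correlation $r>0$ have correlation $\frac2\pi\arcsin r>0.63r$, and overwriting an entry changes at most its own sign. So taking signs gives exact recovery in that model for every $\varepsilon\le r/13$.

Our second result makes no assumption about one of the graphs.

**Theorem 1.3.** *Fix $p\in(0,1)$ and $\gamma\in(0,1/2]$. There is a randomized algorithm running in time $n^{O(\gamma^{-2}\log(1/\gamma))}$ such that the following holds with probability $1-o(1)$ over $G\sim G(n,p)$. For every graph $G'$ on $n$ vertices, the algorithm finds, with probability $1-o(1)$, a relabeling of $G'$ whose number of disagreements with $G$ is within $\gamma n^2$ of the minimum.*

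For two arbitrary graphs, Arora, Frieze and Kaplan [AFK02] achieve this accuracy in time $n^{O(\gamma^{-2}\log n)}$. Corollary 4.3 applies our scheme to adversaries limited only in their total number of flips, who may rewrite some vertices completely.

**The role of RIP.** The algorithm of [BBKS24] lists planted cliques by correlating rows of the adjacency matrix with entrywise products of three rows. The products formed from random edges satisfy RIP, so an adversarial row correlates with few of them. The algorithm never has to verify this property.

We use the same plan with a different operator. The agreement achieved by a permutation matrix $\Pi$ is a linear function of $\Pi\otimes\Pi$. We show that the corresponding linear map is close to an isometry on a relaxation of the set of these tensors, provided the relaxation is sparse. Guessing the partners of constantly many vertices supplies the sparsity. As in [BBKS24], only the truth of RIP matters. In Theorem 1.2, the algorithm does not even see the matrices that satisfy it.

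**Other ingredients.** Guessing constantly many partners is also the first step in [DL22]. Our semidefinite constraints, and the truncation in Appendix A, come from work on the noncommutative Grothendieck inequality [Pis78, Haa85, NRV14]. Our low-overlap constraints play the role of entropy maximization in list-decodable learning [KKK19, RY20]. The passage from short lists to a permutation uses techniques of [AFK02, FK99].

## 2 Overview of our algorithm

Throughout, $A$ and $B$ are symmetric matrices with entries in $[-1,1]$, and $A_i$ is the $i$-th row of $A$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Euclidean norm of a matrix or tensor. For a permutation $\pi$, set
$$W^\pi_{ik}=A_{ik}B_{\pi(i)\pi(k)},\qquad \mathrm{val}(\pi)=\frac1{n^2}\sum_{i,k}W^\pi_{ik}.$$
Accuracy and model parameters are constants, $n$ is large, and "with high probability" means with probability $1-o(1)$.

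**Recalling the argument of [BBKS24].** Suppose a unit vector has inner product at least $\tau$ with each of $m$ columns of a matrix. Then the average of those columns has norm at least $\tau$. If the matrix satisfies RIP at sparsity $m$, the same average has norm $O(1/\sqrt m)$. Hence $m=O(1/\tau^2)$, however the unit vector was chosen.

For us, the adversary's vector is $B$ and the columns are the relabelings of $A$. There are $n!$ of these, so we also need a way to search among them.

### 2.1 The naive seeded algorithm

For a permutation $\pi$ and $z\in\{-1,0,1\}^n$, define the score
$$M_{\pi,z}(i,j)=\frac1n\sum_k z_kA_{ik}B_{j\pi(k)},\qquad\text{so that}\qquad M_{\pi,z}(i,\pi(i))=\frac{(W^\pi z)_i}{n}.$$
Below the threshold, $M_{\pi^*,\mathbf 1}(i,j)$ is large exactly when $j=\pi^*(i)$. We can estimate it by sampling $s$ seed vertices and guessing their partners. Making all $n^2$ estimates accurate takes $s=\Theta(\log n)$. With constant $s$, a small constant fraction of the false pairs survives.

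To make this precise, fix $h,\alpha,\delta\in(0,1)$ and put $s=\lceil2\alpha^{-2}\log(12/\delta)\rceil$. For $a,b\in[n]^s$ and $\zeta\in\{-1,0,1\}^s$, let
$$\Omega(a,b,\zeta)=\Big\{(i,j):\Big|\frac1s\sum_{t=1}^s\zeta_tA_{ia_t}B_{jb_t}\Big|\ge h\Big\}.$$
Let $\mathcal F(h,\alpha,\delta)$ be the family of all such sets that have at most $\delta n^2$ elements. It can be listed in time $n^{O(s)}$.

**Lemma 2.1.** *Fix $\pi$ and $z$, and suppose that at most $\delta n^2/2$ pairs satisfy $|M_{\pi,z}(i,j)|>h-\alpha$. Then some $\Omega\in\mathcal F(h,\alpha,\delta)$ contains $(i,\pi(i))$ for all but at most $\delta n$ of the vertices $i$ with $|M_{\pi,z}(i,\pi(i))|\ge h+\alpha$.*

*Proof.* Draw the $a_t$ independently and uniformly, and put $b_t=\pi(a_t)$ and $\zeta_t=z_{a_t}$. Call $(i,j)$ bad if its sample average differs from $M_{\pi,z}(i,j)$ by at least $\alpha$. By Hoeffding's inequality, this has probability at most $2e^{-\alpha^2s/2}\le\delta/6$.

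By Markov's inequality, with probability at least $1-1/3-1/6$ there are at most $\delta n^2/2$ bad pairs, and at most $\delta n$ bad pairs of the form $(i,\pi(i))$. For such a draw, $\Omega(a,b,\zeta)$ has at most $\delta n^2$ elements and contains the required pairs. $\square$

A typical vertex may still have $\delta n$ candidates. What we have gained is that a matrix supported on $\Omega$ has only $\delta n^2$ parameters, far fewer than the number of random entries of $A$.

### 2.2 Tensoring: an isometry on sparse matrices

For an $n\times n$ matrix $A$, define a linear map $H_A:\mathbb R^{n^4}\to\mathbb R^{n\times n}$ by
$$(H_AT)_{jl}=\sum_{i,k}A_{ik}T_{ijkl}.$$
With $(X\otimes Y)_{ijkl}=X_{ij}Y_{kl}$, this says $H_A(X\otimes Y)=X^\top AY$. We apply $H_A$ to the following relaxation of permutations.

**Definition 2.2** (Pseudo-matching). A *pseudo-matching* $\mu$ is the law of a centered, jointly Gaussian pair $(X,Y)$ of $n\times n$ matrices with
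$$\mathbb E XX^\top,\quad \mathbb E X^\top X,\quad \mathbb E YY^\top,\quad \mathbb E Y^\top Y\ \preceq\ I.$$
It is *supported on* $(\Omega,\Omega')$ if $X$ vanishes outside $\Omega$ and $Y$ vanishes outside $\Omega'$. It is *$\delta$-sparse* if this holds for some sets of size at most $\delta n^2$. We write
$$T_\mu=\mathbb E[X\otimes Y],\qquad \mathrm{ov}(\mu,\mu')=\mathbb E\langle X,X'\rangle^2,$$
where $(X',Y')\sim\mu'$ is independent of $(X,Y)$.

A pseudo-matching is specified by its covariance matrix, on which these conditions are semidefinite constraints. Both $T_\mu$ and the overlap $\mathrm{ov}(\mu,\mu')$ are linear in the covariance of $\mu$.

**Lemma 2.3.** *For all pseudo-matchings $\mu,\mu'$ and every matrix $Z$,*
$$\|T_\mu\|_F\le n,\qquad |\langle T_\mu,T_{\mu'}\rangle|\le n\sqrt{\mathrm{ov}(\mu,\mu')},\qquad \|H_ZT_\mu\|_F\le\|Z\|_F.$$

*Proof.* We have $\mathbb E\|X\|_F^2\le n$ and $\mathbb E\|Y\|_F^2\le n$. Hence $\|T_\mu\|_F\le\mathbb E\|X\|_F\|Y\|_F\le n$ and $\mathbb E\langle Y,Y'\rangle^2\le n^2$. The second bound is Cauchy–Schwarz applied to $\langle T_\mu,T_{\mu'}\rangle=\mathbb E\langle X,X'\rangle\langle Y,Y'\rangle$. For the third, every matrix $N$ satisfies
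$$\langle N,H_ZT_\mu\rangle=\mathbb E\langle XN,ZY\rangle\le\big(\mathbb E\|XN\|_F^2\big)^{1/2}\big(\mathbb E\|ZY\|_F^2\big)^{1/2}\le\|N\|_F\|Z\|_F.\qquad\square$$

Without sparsity, the relaxation carries no information. An orthogonal matrix that maps the eigenbasis of one graph to that of the other aligns even two independent random graphs. The next property rules out such solutions when the support is small.

**Definition 2.4** (RIP for pseudo-matchings). A symmetric $A\in[-1,1]^{n\times n}$ is *$(\delta,\eta)$-RIP* if there is $v\in[0,1]$ such that all $\delta$-sparse pseudo-matchings $\mu,\mu'$ satisfy
$$\big|\langle H_AT_\mu,H_AT_{\mu'}\rangle-v\langle T_\mu,T_{\mu'}\rangle\big|\le\eta n^2.$$

Relabeling the vertices preserves this property. The zero matrix has it with $v=0$.

**Theorem 2.5** (Proved in Appendix A). *There is an absolute constant $C_*\ge1$ such that the following holds for every fixed $\eta\in(0,1/2]$. Let $A$ be symmetric with zero diagonal and i.i.d. mean-zero entries in $[-1,1]$ above the diagonal. Then $A$ is $(\eta^{C_*},\eta)$-RIP with high probability.*

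The supports in Definition 2.4 may depend on $A$, so it does not matter that the adversary influences them. Here is our version of the averaging step of [BBKS24].

**Lemma 2.6.** *Let $A$ be $(\delta,\eta)$-RIP. Let $\mu_1,\dots,\mu_m$ be $\delta$-sparse pseudo-matchings with pairwise overlaps at most $\eta^2n^2$, where $m\ge1/\eta$. Then every matrix $N$ satisfies*
$$\frac1m\sum_{t=1}^m\langle H_AT_{\mu_t},N\rangle\le\sqrt{3\eta}\;n\,\|N\|_F.$$

*Proof.* Put $u_t=H_AT_{\mu_t}$. Lemma 2.3 gives $\|u_t\|_F\le n$. Together with RIP, it also gives $\langle u_t,u_{t'}\rangle\le2\eta n^2$ for $t\ne t'$. So the average of the $u_t$ has squared norm at most $(1/m+2\eta)n^2\le3\eta n^2$. Now apply Cauchy–Schwarz. $\square$

**The greedy procedure.** We repeatedly find a sparse pseudo-matching that correlates with $B$ and has small overlap with all earlier ones. By Lemma 2.6, only constantly many can be found. Afterwards, every large part of $\pi^*$ must overlap one of them, since otherwise we could continue. This forces most pairs $(i,\pi^*(i))$ to have constant variance in some pseudo-matching that we found. Each vertex lies in only constantly many such pairs, so we can now afford $O(\log n)$ seeds.

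When both graphs are corrupted, the two sets of corruptions may also correlate with each other, and RIP says nothing about this term. We cancel it with a convex penalty. The term contributes at most $4\min(\varepsilon_1,\varepsilon_2)n$ per matched vertex, while a true match earns at least about $(\rho-2\varepsilon_1-2\varepsilon_2)n$. The latter is larger whenever $\varepsilon_1+\varepsilon_2<\rho/4$.

## 3 Semirandom graph matching below the threshold

This section proves part 1 of Theorem 1.2. Part 2 is proved in Appendix C.

Given a penalty $\beta\ge0$, define
$$\mathrm{mass}(\mu)=\sum_i\max_k\sum_{j,l}|(T_\mu)_{ijkl}|,\qquad \mathrm{obj}(\mu)=\langle H_AT_\mu,B\rangle-\beta n\cdot\mathrm{mass}(\mu).$$
The objective is a concave function of the covariance of $\mu$.

> **Algorithm 1** (short lists). The input is $A$, $B$, a family $\mathcal F$ of subsets of $[n]^2$, a penalty $\beta$ and an accuracy $\theta\in(0,1/2]$. Put $\eta=\theta^2/36$ and $\mathcal M=\emptyset$.
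>
> 1. For each pair $\Omega,\Omega'\in\mathcal F$, repeat the following.
>    - Maximize $\mathrm{obj}(\mu)$, to additive error $\theta n^2$, over pseudo-matchings supported on $(\Omega,\Omega')$ that satisfy $\mathrm{ov}(\mu,\mu')\le\eta^2n^2$ for all $\mu'\in\mathcal M$.
>    - If the solution found has $\mathrm{obj}(\mu)\ge\theta n^2$, add it to $\mathcal M$. Otherwise move to the next pair.
> 2. Output $L=\{(i,j):\mathbb E_\mu X_{ij}^2\ge\eta^2\text{ for some }\mu\in\mathcal M\}$.

Each feasible region is convex and polynomially bounded, and it contains a ball of inverse polynomial radius around a small multiple of the identity covariance. The ellipsoid method [GLS88] therefore finds a feasible point of the required quality in polynomial time.

We write $L(i)=\{j:(i,j)\in L\}$ for the list of $i$, and $S_\pi=\{i:\pi(i)\in L(i)\}$ for the set of vertices whose lists contain their image under $\pi$. The guarantee of Algorithm 1 is deterministic.

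**Lemma 3.1.** *Suppose that every set in $\mathcal F$ has size at most $\delta n^2$. Suppose also that $A=\bar A+E$ and $B=\bar B+E'$, where $\bar A$ and $\bar B$ are $(\delta,\eta)$-RIP and*
$$\max_{j,l}|E'_{jl}|\cdot\max_i\sum_k|E_{ik}|\le\beta n.$$
*Then Algorithm 1 runs in time $\mathrm{poly}(n,|\mathcal F|)$, and $|L(i)|\le\eta^{-3}$ for all $i$.*

*Moreover, let $\pi$ be any permutation, let $\Omega,\Omega'\in\mathcal F$, and let $w,w'\in[-1,1]^n$. Suppose that $(i,\pi(i))\in\Omega\setminus L$ whenever $w_i\neq0$, and $(k,\pi(k))\in\Omega'$ whenever $w'_k\ne0$. Then*
$$w^\top W^\pi w'\le\beta n\|w\|_1+2\theta n^2.$$

*Proof.* Let $\mu^\top$ be the law of $(X^\top,Y^\top)$. It is a pseudo-matching, and transposition preserves sparsity and overlaps. Expanding $A$ and then $B$ gives
$$\langle H_AT_\mu,B\rangle=\langle H_{\bar A}T_\mu,B\rangle+\langle H_{\bar B}T_{\mu^\top},E\rangle+\sum_{i,j,k,l}E_{ik}E'_{jl}(T_\mu)_{ijkl}.$$
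By hypothesis, the last sum is at most $\beta n\cdot\mathrm{mass}(\mu)$. Thus
$$\mathrm{obj}(\mu)\le\langle H_{\bar A}T_\mu,B\rangle+\langle H_{\bar B}T_{\mu^\top},E\rangle.$$

Suppose that $\mathcal M$ reaches size $\lceil1/\eta\rceil$. Average the last inequality over $\mathcal M$ and apply Lemma 2.6 to both terms. Since $\|B\|_F\le n$ and $\|E\|_F\le2n$, we get
$$\theta n^2\le3\sqrt{3\eta}\,n^2=\tfrac{\sqrt3}{2}\theta n^2,$$
a contradiction. Hence $|\mathcal M|\le1/\eta$, which bounds the running time. Each $\mu\in\mathcal M$ has $\sum_j\mathbb E X_{ij}^2\le1$, so it contributes at most $\eta^{-2}$ elements to $L(i)$. This bounds the list size.

For the last claim, let $\Pi_{ij}=\mathbf 1[j=\pi(i)]$ and let $g$ be a standard Gaussian scalar. Let $\mu$ be the law of
$$X=g\,\mathrm{diag}(w)\Pi,\qquad Y=g\,\mathrm{diag}(w')\Pi.$$
This is a pseudo-matching supported on $(\Omega,\Omega')$. It has $\langle H_AT_\mu,B\rangle=w^\top W^\pi w'$ and $\mathrm{mass}(\mu)\le\|w\|_1$. For every $\mu'$ in the final $\mathcal M$, the triangle inequality in $L^2$ and the definition of $L$ give
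$$\sqrt{\mathrm{ov}(\mu,\mu')}=\Big(\mathbb E\Big(\sum_iw_iX'_{i\pi(i)}\Big)^2\Big)^{1/2}\le\eta\|w\|_1\le\eta n.$$
So $\mu$ was feasible when the algorithm left the pair $(\Omega,\Omega')$. The optimum at that time was at most $2\theta n^2$. $\square$

We next collect everything that we need from the clean graphs.

**Lemma 3.2.** *Fix $\eta\in(0,1/2]$. With high probability, the matrices $A^0,B^0$ of Definition 1.1 have the following properties.*

- **(P1)** *Both are $(\eta^{C_*},\eta)$-RIP.*
- **(P2)** *For all $i,i'$, we have $\big|\langle A^0_i,B^0_{i'}\rangle-\rho n\mathbf 1[i=i']\big|\le n^{0.6}$.*
- **(P3)** *For every permutation $\tau$, with set of fixed points $F$, and all $U,V\subseteq[n]$,*
$$\Big|\sum_{i\in U,\,k\in V}A^0_{ik}B^0_{\tau(i)\tau(k)}-\rho\,|U\cap F|\,|V\cap F|\Big|\le n^{1.6}.$$

*Proof.* Property (P1) is Theorem 2.5. The nonzero terms of each inner product in (P2) are independent, so (P2) follows from Hoeffding's inequality and a union bound.

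In (P3), a term has mean $\rho$ if $i\neq k$ and $\{i,k\}=\{\tau(i),\tau(k)\}$, and mean zero otherwise. So the mean of the sum is within $2n$ of $\rho|U\cap F||V\cap F|$. Resampling the two signs of one vertex pair changes the sum by at most $8$. By McDiarmid's inequality, a deviation of $n^{1.6}/2$ has probability $e^{-\Omega(n^{1.2})}$. There are only $4^nn!$ choices of $(\tau,U,V)$. $\square$

From now on, assume that $\varepsilon:=\varepsilon_1+\varepsilon_2\le\rho/4-\gamma$, and set
$$\theta=\gamma^2/8,\qquad\eta=\theta^2/36,\qquad\delta=\eta^{C_*}\le\theta.$$
We condition on (P1)–(P3). These properties survive exchanging $A^0$ with $B^0$ and relabeling both by the same permutation. By exchanging the two inputs if necessary, we may therefore assume $\varepsilon_1\le\varepsilon_2$.

> **Algorithm 2** (exact recovery).
>
> 1. Run Algorithm 1 with $\mathcal F=\mathcal F(\rho/2,\gamma,\delta)$, penalty $\beta=\rho/2$ and accuracy $\theta$.
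> 2. Sample $r=\lceil24\gamma^{-2}\log n\rceil$ independent uniform vertices $a_1,\dots,a_r$.
> 3. For every choice of $b_t\in L(a_t)\cup\{\bot\}$, $t\le r$, compute
> $$\hat M(i,j)=\frac1r\sum_{t:\,b_t\ne\bot}A_{ia_t}B_{jb_t}.$$
> If $\{(i,j):\hat M(i,j)>\rho/2\}$ is the graph of a permutation $\sigma$, and every row of $W^\sigma$ sums to at least $\rho n/2$, output $\sigma$.

Write $M=M_{\pi^*,\mathbf 1}$. Then $nM(i,\pi^*(i'))=\langle A_i,B'_{i'}\rangle$, which is within $2\varepsilon n\le(\rho/2-2\gamma)n$ of $\langle A^0_i,B^0_{i'}\rangle$. So (P2) gives
$$M(i,\pi^*(i))\ge\rho/2+\gamma,\qquad |M(i,j)|\le\rho/2-\gamma\quad\text{for }j\ne\pi^*(i).\tag{1}$$

We show that the lists contain most of $\pi^*$, and then that the final test accepts no other permutation.

**Lemma 3.3.** *$|S_{\pi^*}|\ge(1-\gamma/2)n$.*

*Proof.* Take $\bar A=A^0$, and let $\bar B$ be $B^0$ relabeled by $\pi^*$. The rows of $E=A-\bar A$ have $\ell_1$ norm at most $2\varepsilon_1n$, and the entries of $E'=B-\bar B$ are at most $2$ in absolute value. Since $4\varepsilon_1\le2\varepsilon\le\beta$, Lemma 3.1 applies.

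By (1), only $n$ pairs have $|M(i,j)|>\rho/2-\gamma$. Lemma 2.1 therefore gives $\Omega\in\mathcal F$ for which $U=\{i:(i,\pi^*(i))\in\Omega\}$ has size at least $(1-\delta)n$. Let $V=U\setminus S_{\pi^*}$. By (1), every row of $W^{\pi^*}$ sums to at least $(\rho/2+\gamma)n$. Lemma 3.1, with $\Omega'=\Omega$, now gives
$$(\rho/2+\gamma)n|V|-\delta n^2\le\mathbf 1_V^\top W^{\pi^*}\mathbf 1_U\le(\rho/2)n|V|+2\theta n^2.$$
Thus $|V|\le3\theta n/\gamma=3\gamma n/8$. At most $\delta n\le\gamma n/8$ further vertices lie outside $U$. $\square$

**Lemma 3.4.** *Every row of $W^\sigma$ sums to at least $\rho n/2$ if and only if $\sigma=\pi^*$.*

*Proof.* By (1), $\pi^*$ has this property. Suppose that $\sigma$ has it, and let $\tau=(\pi^*)^{-1}\sigma$. Undoing the corruptions changes each row sum by at most $2\varepsilon n$, so
$$\sum_kA^0_{ik}B^0_{\tau(i)\tau(k)}\ge2\gamma n\qquad\text{for every }i.\tag{2}$$
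Let $D$ be the set of vertices moved by $\tau$. Sum (2) over $i\in D$ and apply (P3) with $U=D$ and $V=[n]$. This gives $|D|\le n^{0.6}/(2\gamma)$.

If $i\in D$, then by (P2) the left side of (2) is at most $\langle A^0_i,B^0_{\tau(i)}\rangle+2|D|=o(n)$. This is a contradiction, so $D$ is empty. $\square$

*Proof of Theorem 1.2, part 1.* Consider the choice with $b_t=\pi^*(a_t)$ when $a_t\in S_{\pi^*}$, and $b_t=\bot$ otherwise. Each $\hat M(i,j)$ is then an average of $r$ independent variables in $[-1,1]$. By Lemma 3.3, its mean is within $\gamma/2$ of $M(i,j)$.

By Hoeffding's inequality, $|\hat M(i,j)-M(i,j)|<\gamma$ for all pairs, except with probability $2n^2e^{-\gamma^2r/8}\le2/n$. By (1), this choice then produces $\pi^*$. By Lemma 3.4, the algorithm accepts $\pi^*$ and nothing else.

Both $\eta$ and $\delta$ are $\gamma^{O(1)}$. Hence $|\mathcal F|$ and the number $(\eta^{-3}+1)^r$ of choices in step 3 are both $n^{O(\gamma^{-2}\log(1/\gamma))}$. $\square$

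## 4 Matching a random graph with an arbitrary graph

We now let $B$ be arbitrary. There need not be a distinguished permutation, but a single collection of short lists captures the value of all permutations at once.

**Theorem 4.1.** *There is an absolute constant $C$ such that, for every fixed $\gamma\in(0,1/2]$, a randomized algorithm running in time $n^{O(\gamma^{-2}\log(1/\gamma))}$ has the following guarantee. Let $A^0$ be a random matrix as in Theorem 2.5. With high probability over $A^0$, for all symmetric $A,B\in[-1,1]^{n\times n}$ with $\|A-A^0\|_F\le\gamma^Cn$, the algorithm on input $(A,B)$ finds:*

1. *lists $L(i)$ of size at most $\gamma^{-C}$ such that, for every $\pi$, the entries of $W^\pi$ outside $S_\pi\times S_\pi$ have a sum of absolute value at most $\gamma n^2$;*
2. *with probability $1-o(1)$, a permutation $\sigma$ with $\mathrm{val}(\sigma)\ge\max_\pi\mathrm{val}(\pi)-\gamma$.*

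It suffices to obtain errors $2\gamma$ and $7\gamma$ in the two parts and then rescale $\gamma$. Set
$$\theta=\gamma/8,\qquad\eta=\theta^2/36,\qquad\delta=(\eta/3)^{C_*},\qquad\alpha=\gamma/12.$$
With high probability, $A^0$ is $(\delta,\eta/3)$-RIP and $\|A^0\|=O(\sqrt n)$ (Fact A.1). By Lemma 2.3, replacing $A^0$ with $A$ changes the first inner product in Definition 2.4 by at most $2n\|A-A^0\|_F$. So, for $C$ large enough,
$$A\text{ is }(\delta,\eta)\text{-RIP}\qquad\text{and}\qquad\|A\|^2\le\alpha^2\delta n^2/2.\tag{3}$$

Run Algorithm 1 with $\mathcal F=\mathcal F(2\alpha,\alpha,\delta)$, penalty $\beta=0$ and accuracy $\theta$. Lemma 3.1 applies with $\bar A=A$, $E=0$, $\bar B=0$ and $E'=B$. The lists have size at most $\ell:=\eta^{-3}$.

**Lemma 4.2.** *Let $\pi$ be any permutation and let $w,w'\in\{-1,0,1\}^n$, where $w$ vanishes on $S_\pi$. Then $|w^\top W^\pi w'|\le\gamma n^2$.*

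*Proof.* Let $x,z\in\{-1,0,1\}^n$. Each column of $M_{\pi,z}$ has the form $Au/n$ with $\|u\|_2^2\le n$. Hence $\|M_{\pi,z}\|_F^2\le\|A\|^2$. By (3), at most $\delta n^2/2$ of its entries exceed $\alpha$ in absolute value.

Lemma 2.1 thus gives $\Omega\in\mathcal F$ that contains $(i,\pi(i))$ for all but at most $\delta n$ of the vertices with $|(W^\pi z)_i|\ge\gamma n/4$. Let $\bar x$ be $x$ with the coordinates satisfying $(i,\pi(i))\notin\Omega$ set to zero. Then
$$\bar x^\top W^\pi z\ge x^\top W^\pi z-(\gamma/4+\delta)n^2.$$

Apply this with $(x,z)=(w,w')$ to get $\bar w$ and $\Omega$. Apply it again with $(x,z)=(w',\bar w)$ to get $\bar w'$ and $\Omega'$. Since $W^\pi$ is symmetric, Lemma 3.1 gives
$$w^\top W^\pi w'\le\bar w^\top W^\pi\bar w'+(\gamma/2+2\delta)n^2\le(2\theta+\gamma/2+2\delta)n^2\le\gamma n^2.$$
Replacing $w$ by $-w$ gives the lower bound. $\square$

*Proof of Theorem 4.1.* Apply Lemma 4.2 to the blocks $S_\pi^c\times[n]$ and $S_\pi^c\times S_\pi$. By the symmetry of $W^\pi$, this proves part 1 with error $2\gamma$.

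For part 2, we reduce to an optimization problem in constant dimension. Let $Q$ be the symmetric matrix indexed by $L$ with $Q_{(i,j),(k,l)}=A_{ik}B_{jl}$. Then $\|Q\|_F\le|L|\le\ell n$. Let $\lambda_1,\dots,\lambda_d$ be its eigenvalues of absolute value at least $\gamma n$, with orthonormal eigenvectors $u_1,\dots,u_d$. We have
$$d\le\ell^2/\gamma^2,\qquad|\lambda_t|\le\ell n,\qquad\|u_t\|_\infty=\frac{\|Qu_t\|_\infty}{|\lambda_t|}\le\frac{\sqrt{\ell n}}{\gamma n}.$$

For an $n\times n$ matrix $Z$, let $Z_L$ be the vector of its entries in $L$. Define
$$\phi(Z)=\Big(\frac{\langle u_t,Z_L\rangle}{\sqrt n}\Big)_{t\le d},\qquad q(y)=\sum_{t\le d}\frac{\lambda_t}ny_t^2.$$
The map $\phi$ is linear with coefficients $O(1/n)$, and it sends permutation matrices into the unit ball. On that ball, $q$ is $2\ell$-Lipschitz.

If $\Pi$ is the matrix of $\pi$, then $\Pi_L^\top Q\,\Pi_L$ is the sum of $W^\pi$ over $S_\pi\times S_\pi$. Since $\|\Pi_L\|_2^2\le n$, the discarded eigenvalues contribute at most $\gamma n^2$ in absolute value. Together with part 1, this shows that
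$$|\mathrm{val}(\pi)-q(\phi(\Pi))|\le3\gamma\qquad\text{for every }\pi.\tag{4}$$

Cover $[-1,1]^d$ by constantly many cubes of diameter at most $\gamma/(4\ell)$. For each cube, use linear programming to find a doubly stochastic $Z$ with $\phi(Z)$ in the cube, if there is one. Round $Z$ to a permutation with Lemma B.1, which moves $\phi$ by $o(1)$. Output the permutation of largest value among those found.

The cube containing the image of an optimal permutation yields a permutation whose image is within $\gamma/(2\ell)$ of it. By (4) and the Lipschitz bound, its value is within $7\gamma$ of the optimum. $\square$

*Proof of Theorem 1.3.* Let $A=A^0$ be the $0/1$ adjacency matrix of $G$ with $p$ subtracted off the diagonal, and let $B$ be the $0/1$ adjacency matrix of $G'$. The number of disagreements under $\pi$ is $-n^2\mathrm{val}(\pi)$ plus a term that does not depend on $\pi$. Apply Theorem 4.1. $\square$

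**Corollary 4.3** (Total budgets). *Fix $\gamma\in(0,1/2]$. In Definition 1.1, let the adversary instead flip any $\varepsilon_1n^2/2$ pairs of $A^0$ and any $\varepsilon_2n^2/2$ pairs of $B^0$, where $\varepsilon_1\le\gamma^{C'}$ for a large absolute constant $C'$. In polynomial time and with high probability, we can find:*

1. *a permutation that agrees with $\pi^*$ on $xn$ vertices, where $x^2\ge1-(4\varepsilon_2+\gamma)/\rho$;*
2. *lists of constant size that contain $\pi^*(i)$ for $yn$ vertices $i$, where $y^2\ge1-(2\varepsilon_2+\gamma)/\rho$.*

*Proof.* Apply Theorem 4.1 with accuracy $\gamma/4$, noting that $\|A-A^0\|_F\le2\sqrt{\varepsilon_1}\,n$. Put $\varepsilon=\varepsilon_1+\varepsilon_2$. The corruptions change each $W^\pi$ by at most $2\varepsilon n^2$ in entrywise $\ell_1$ norm. So (P3) gives
$$\rho-2\varepsilon-\gamma/4-o(1)\le\mathrm{val}(\pi^*)-\gamma/4\le\mathrm{val}(\sigma)\le\rho x^2+2\varepsilon+o(1).$$
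This proves the first claim.

By (P3) with $\tau$ the identity, the entries of $W^{\pi^*}$ outside $S_{\pi^*}\times S_{\pi^*}$ sum to at least $(\rho(1-y^2)-2\varepsilon-o(1))n^2$. This sum is at most $\gamma n^2/4$, which proves the second claim. $\square$

The second bound is optimal up to $\gamma$. With budget $\varepsilon_2=\rho(1-y^2)/2+o(1)$, the adversary can make every pair that is not inside a given set of $yn$ vertices independent of $A^0$.

## 5 Discussion

Three questions are not settled by our results.

**1) Sparse graphs.** All our guarantees concern dense graphs. The proof of Theorem 2.5 compares $\delta n^2$ parameters with $\Theta(n^2)$ random bits, and this comparison fails for $G(n,p)$ with $p=o(1)$. Can a constant fraction of adversarial edge changes be tolerated when $p=n^{-\Omega(1)}$? For worst-case graphs, matching up to a small fraction of the edges is hard under Feige's random 3XOR hypothesis [OWWZ14].

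**2) Large total budgets on both graphs.** Theorem 1.2 is sharp for every split of the per-vertex budget. Corollary 4.3, in contrast, needs one of the two total budgets to be small. What can be recovered efficiently when both are large?

**3) The exponent.** Our running time has exponent $O(\gamma^{-2}\log(1/\gamma))$, which comes from guessing the partners of seeds. We do not know whether time $f(\gamma)\,n^{O(1)}$ is possible.

## References

- **[AFK02]** S. Arora, A. Frieze, H. Kaplan. A new rounding procedure for the assignment problem with applications to dense graph arrangement problems. *Math. Programming*, 2002.
- **[AH24]** T. Ameen, B. Hajek. Robust graph matching when nodes are corrupt. *ICML*, 2024.
- **[BBKS24]** J. Błasiok, R.-D. Buhai, P. K. Kothari, D. Steurer. Semirandom planted clique and the restricted isometry property. *FOCS*, 2024.
- **[BCL+19]** B. Barak, C.-N. Chou, Z. Lei, T. Schramm, Y. Sheng. (Nearly) efficient algorithms for the graph matching problem on correlated random graphs. *NeurIPS*, 2019.
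- **[BDDW08]** R. Baraniuk, M. Davenport, R. DeVore, M. Wakin. A simple proof of the restricted isometry property for random matrices. *Constr. Approx.*, 2008.
- **[BES80]** L. Babai, P. Erdős, S. Selkow. Random graph isomorphism. *SIAM J. Comput.*, 1980.
- **[DL22]** J. Ding, Z. Li. A polynomial time iterative algorithm for matching Gaussian matrices with non-vanishing correlation. arXiv, 2022.
- **[DL23]** J. Ding, Z. Li. A polynomial-time iterative algorithm for random graph matching with non-vanishing correlation. arXiv, 2023.
- **[DMWX21]** J. Ding, Z. Ma, Y. Wu, J. Xu. Efficient random graph matching via degree profiles. *Probab. Theory Related Fields*, 2021.
- **[FK99]** A. Frieze, R. Kannan. Quick approximation to matrices and applications. *Combinatorica*, 1999.
- **[FMWX23]** Z. Fan, C. Mao, Y. Wu, J. Xu. Spectral graph matching and regularized quadratic relaxations I, II. *Found. Comput. Math.*, 2023.
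- **[GLS88]** M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
- **[Haa85]** U. Haagerup. The Grothendieck inequality for bilinear forms on $C^*$-algebras. *Adv. Math.*, 1985.
- **[KKK19]** S. Karmalkar, A. Klivans, P. K. Kothari. List-decodable linear regression. *NeurIPS*, 2019.
- **[Li25]** Z. Li. Robust random graph matching in Gaussian models via vector approximate message passing. *COLT*, 2025.
- **[MRT23]** C. Mao, M. Rudelson, K. Tikhomirov. Exact matching of random graphs with constant correlation. *Probab. Theory Related Fields*, 2023.
- **[MWXY23]** C. Mao, Y. Wu, J. Xu, S. H. Yu. Random graph matching at Otter's threshold via counting chandeliers. *STOC*, 2023.
- **[NRV14]** A. Naor, O. Regev, T. Vidick. Efficient rounding for the noncommutative Grothendieck inequality. *Theory of Computing*, 2014.
- **[OWWZ14]** R. O'Donnell, J. Wright, C. Wu, Y. Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. *SODA*, 2014.
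- **[PG11]** P. Pedarsani, M. Grossglauser. On the privacy of anonymized networks. *KDD*, 2011.
- **[Pis78]** G. Pisier. Grothendieck's theorem for noncommutative $C^*$-algebras, with an appendix on Grothendieck's constants. *J. Funct. Anal.*, 1978.
- **[RV13]** M. Rudelson, R. Vershynin. Hanson–Wright inequality and sub-gaussian concentration. *Electron. Commun. Probab.*, 2013.
- **[RY20]** P. Raghavendra, M. Yau. List decodable learning via sum of squares. *SODA*, 2020.
- **[Ver18]** R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

## A Restricted isometry for pseudo-matchings

Let $A$ be as in Theorem 2.5, and let $v\le1$ be the variance of its off-diagonal entries. All implied constants in this appendix are absolute. We use two standard results.

**Fact A.1** ([Ver18, Section 4.4]). *With probability $1-O(e^{-n})$, we have $\|A\|=O(\sqrt n)$.*

**Fact A.2** (Hanson–Wright inequality [RV13]). *There is $c>0$ such that, if $x$ has independent mean-zero coordinates in $[-1,1]$, then for every matrix $Q$ and every $t>0$,*
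$$\Pr\big[|x^\top Qx-\mathbb E x^\top Qx|>t\big]\le2\exp\big(-c\min\{t^2/\|Q\|_F^2,\ t/\|Q\|\}\big).$$

We first prove the isometry for matrices of bounded operator norm, by a net argument in the style of [BDDW08]. Let $\mathrm{clip}(Z)$ be $Z$ with every singular value above $1$ replaced by $1$. This is the Euclidean projection onto the convex set $\{\|Z\|\le1\}$, so it is $1$-Lipschitz in the Frobenius norm. Define
$$\mathcal C_\delta=\{\mathrm{clip}(Z):Z\text{ has at most }\delta n^2\text{ nonzero entries and }\|Z\|_F\le\sqrt n\},$$
$$\Delta(X,Y,X',Y')=\langle X^\top AY,X'^\top AY'\rangle-v\langle X,X'\rangle\langle Y,Y'\rangle.$$

**Lemma A.3.** *Let $\xi>0$ be fixed and smaller than a suitable absolute constant, and let $\delta=\xi^3$. With high probability, $|\Delta|\le O(\xi n^2)$ on all of $\mathcal C_\delta^4$.*

*Proof.* Fix four matrices of operator norm at most $1$, and put $P=XX'^\top$ and $R=Y'Y^\top$. The first term of $\Delta$ equals $\mathrm{tr}(APAR)$, and
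$$\mathbb E\,\mathrm{tr}(APAR)=v\sum_{i\ne j}\big(P_{jj}R_{ii}+P_{ji}R_{ji}\big).$$
Since $\|P\|_F,\|R\|_F\le\sqrt n$, this is within $2n$ of $v\,\mathrm{tr}P\,\mathrm{tr}R=v\langle X,X'\rangle\langle Y,Y'\rangle$.

Let $x$ list the entries of $A$ above the diagonal. The linear maps $x\mapsto X^\top AY$ and $x\mapsto X'^\top AY'$ have norm at most $\sqrt2$. So the first term of $\Delta$ is $x^\top Qx$ for a matrix with $\|Q\|\le2$, and hence $\|Q\|_F^2\le2n^2$. Fact A.2 gives
$$\Pr\big[|\Delta|>\xi n^2+2n\big]\le2e^{-c\xi^2n^2/2}.\tag{5}$$

There are at most $(e/\delta)^{\delta n^2}$ supports of size $\lfloor\delta n^2\rfloor$. On each one, the Frobenius ball of radius $\sqrt n$ has a $\xi\sqrt n$-net of size at most $(3/\xi)^{\delta n^2}$. Clipping these points gives a $\xi\sqrt n$-net of $\mathcal C_\delta$ of size $\exp(O(\xi^3\log(1/\xi))n^2)$. For small $\xi$, a union bound in (5) covers all quadruples of net points.

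Finally, move one argument of $\Delta$ by at most $\xi\sqrt n$ in Frobenius norm, with all arguments of operator norm at most $1$. The first term changes by at most $\xi\sqrt n\,\|A\|\,\|A\|_F$, which is $O(\xi n^2)$ by Fact A.1. The second changes by at most $\xi n^2$. Four such moves extend the bound from the net to $\mathcal C_\delta^4$. $\square$

Next we show that a sample from a pseudo-matching is close to a matrix of bounded operator norm. For $K\ge1$, put $\tilde X=K\,\mathrm{clip}(X/K)$ if $\|X\|_F\le K\sqrt n$, and $\tilde X=0$ otherwise. Then $\tilde X^\top\tilde X\preceq X^\top X$. If $X$ has at most $\delta n^2$ nonzero entries, then $\tilde X/K\in\mathcal C_\delta$.

**Lemma A.4.** *If $X$ is a centered Gaussian matrix with $\mathbb E XX^\top\preceq I$ and $\mathbb E X^\top X\preceq I$, then $\mathbb E\|X-\tilde X\|_F^2\le3n/K^2$.*

*Proof.* Let $s_1,\dots,s_n$ be the singular values of $X$. If $\|X\|_F\le K\sqrt n$, then
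$$\|X-\tilde X\|_F^2=\sum_i(s_i-K)_+^2\le K^{-2}\sum_is_i^4.$$
Otherwise,
$$\|X-\tilde X\|_F^2=\|X\|_F^2\le\frac{\|X\|_F^4}{K^2n}\le K^{-2}\sum_is_i^4.$$

Let $Z$ be an independent copy of $X$. Wick's formula gives
$$\mathbb E\sum_is_i^4=\mathbb E\,\mathrm{tr}\big[(X^\top X)^2\big]=\mathrm{tr}\big[(\mathbb E X^\top X)^2\big]+\mathrm{tr}\big[(\mathbb E XX^\top)^2\big]+\mathbb E\,\mathrm{tr}\big[(X^\top Z)^2\big].$$
The first two terms are at most $n$ each. The third is at most $\mathbb E\|X^\top Z\|_F^2=\mathrm{tr}[(\mathbb E XX^\top)^2]\le n$. $\square$

*Proof of Theorem 2.5.* We choose $K$ and $\xi$ at the end. Put $\delta=\xi^3$, and fix an $A$ that satisfies Fact A.1 and Lemma A.3. All expectations below are over the pseudo-matchings only.

Let $\mu$ be a $\delta$-sparse pseudo-matching, and put $\tilde T_\mu=\mathbb E[\tilde X\otimes\tilde Y]$. Then
$$T_\mu-\tilde T_\mu=\mathbb E[(X-\tilde X)\otimes Y]+\mathbb E[\tilde X\otimes(Y-\tilde Y)].$$
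By Cauchy–Schwarz and Lemma A.4, $\|T_\mu-\tilde T_\mu\|_F=O(n/K)$.

The same bound holds after applying $H_A$. Indeed, for $\|N\|_F=1$,
$$\langle N,H_A(T_\mu-\tilde T_\mu)\rangle=\mathbb E\langle X-\tilde X,AYN^\top\rangle+\mathbb E\langle A\tilde XN,Y-\tilde Y\rangle.$$
Here $\mathbb E\|YN^\top\|_F^2\le1$ and $\mathbb E\|\tilde XN\|_F^2\le1$. So the right side is at most $2\|A\|\sqrt{3n}/K=O(n/K)$.

Now let $\mu'$ be another $\delta$-sparse pseudo-matching. Since $\Delta$ is linear in each argument, Lemma A.3 gives
$$\big|\langle H_A\tilde T_\mu,H_A\tilde T_{\mu'}\rangle-v\langle\tilde T_\mu,\tilde T_{\mu'}\rangle\big|=\big|\mathbb E\,\Delta(\tilde X,\tilde Y,\tilde X',\tilde Y')\big|\le O(K^4\xi n^2).$$
By Lemma 2.3, the tensors $T_\mu,T_{\mu'}$ and their images under $H_A$ have norm at most $n$. Removing the tildes therefore costs $O(n^2/K)$, and
$$\big|\langle H_AT_\mu,H_AT_{\mu'}\rangle-v\langle T_\mu,T_{\mu'}\rangle\big|\le O(K^4\xi+1/K)\,n^2.$$

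Take $K$ to be a large constant times $1/\eta$, and $\xi$ a small constant times $\eta^5$. The error is then at most $\eta n^2$. Also $\delta=\Omega(\eta^{15})$, which is at least $\eta^{C_*}$ for a suitable absolute constant $C_*$. $\square$

## B Rounding a fractional matching

The following lemma is a simple case of the rounding procedure of [AFK02].

**Lemma B.1.** *Let $d$ be a constant, and let $\phi:\mathbb R^{n\times n}\to\mathbb R^d$ be linear with coefficients $O(1/n)$. Given a doubly stochastic $Z$, a randomized polynomial-time algorithm finds, with high probability, a permutation matrix $\Pi$ with $\|\phi(\Pi)-\phi(Z)\|_2=o(1)$.*

*Proof.* Identify a map $f:[n]\to[n]$ with the matrix $(\mathbf 1[j=f(i)])_{ij}$. Birkhoff's decomposition followed by Carathéodory's reduction writes $\phi(Z)$, in polynomial time, as a convex combination of the images of at most $d+1$ permutations. We merge these two at a time. So it suffices, given $\sigma,\sigma'$ and $t\in[0,1]$, to find a permutation whose image is within $o(1)$ of $t\phi(\sigma)+(1-t)\phi(\sigma')$.

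Partition $[n]$ into the cycles of $\sigma^{-1}\sigma'$, and cut each cycle longer than $\sqrt n$ into arcs of length $\Theta(\sqrt n)$. Independently on each arc and each uncut cycle, let $f=\sigma$ with probability $t$ and $f=\sigma'$ otherwise. Then $\phi(f)$ has the desired mean, and each of its coordinates has variance $O(n^{-1/2})$. By Chebyshev's inequality, it is within $o(1)$ of its mean with high probability.

A collision $\sigma'(i)=\sigma(i')$ in $f$ requires that $i'$ follow $i$ on a cycle and lie in a different arc. So there are $O(\sqrt n)$ collisions. Changing that many values turns $f$ into a permutation and moves $\phi(f)$ by $O(n^{-1/2})$. $\square$

## C An adversary above the threshold

*Proof of Theorem 1.2, part 2.* Let $\varepsilon=\varepsilon_1+\varepsilon_2>\rho/4$. The adversary will make the law of $(A,B')$ invariant under exchanging vertices $1$ and $2$ in $B'$.

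For $k\ge3$, consider the quadruple $(A^0_{1k},A^0_{2k},B^0_{1k},B^0_{2k})$. These quadruples are independent of each other and of all remaining entries. The exchange swaps the last two coordinates of each quadruple and changes nothing else.

The swap preserves the probability of every pattern whose first two coordinates agree or whose last two coordinates agree. For each sign $x$, the remaining patterns are $(x,-x,x,-x)$, with probability $(1+\rho)^2/16$, and $(x,-x,-x,x)$, with probability $(1-\rho)^2/16$.

The adversary independently selects each quadruple of the form $(x,-x,x,-x)$ with probability $4\rho/(1+\rho)^2$. The unselected ones then exactly balance the pattern $(x,-x,-x,x)$. In each selected quadruple, it chooses the first graph with probability $\varepsilon_1/\varepsilon$ and the second otherwise, and flips one of that graph's two entries uniformly at random. The result is $(y,y,x,-x)$ or $(x,-x,y,y)$, where $x$ and $y$ are independent uniform signs. Both laws are invariant under the swap, so the law of $(A,B')$ is invariant too.

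Each $k$ is selected with probability $\rho/2$. In graph $t\in\{1,2\}$, vertices $1$ and $2$ therefore each receive at most $\frac{\rho}{4\varepsilon}\varepsilon_tn$ flips in expectation, and every other vertex receives at most one. A graph with $\varepsilon_t=0$ receives none. Since $\rho/(4\varepsilon)<1$, Hoeffding's inequality shows that the budgets are respected with high probability. If they would be exceeded, the adversary flips nothing.

Finally, the adversary takes $\pi^*$ to be the identity or the transposition $(1\,2)$ with equal probability. The two resulting laws of $(A,B)$ are at total variation distance $o(1)$. So no algorithm finds $\pi^*$ with probability above $1/2+o(1)$. $\square$
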